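\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A pairing gap in a purely repulsive Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a smooth, nonnegative, radial and compactly supported pair potential, independent of spin, for which the three-dimensional gas of spin $1/2$ fermions has a spin gap in the thermodynamic limit, on an interval of densities. In this phase the magnetization is exactly zero, the one-particle density matrix decays exponentially, and there is no Fermi surface. The main tool is a Peierls estimate in operator norm, which is unaffected by fermionic signs and needs no gap above the ground state. The densities are not dilute, and we do not prove superfluidity.
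\end{abstract}

\tableofcontents

\section{Introduction and main result}

The ground state energy of a dilute Fermi gas with repulsive interactions is given by the formula of Huang and Yang \cite{HY}. Its first two terms were proved by Lieb, Seiringer and Solovej \cite{LSS}, and the third by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS}. To this accuracy the gas looks like a Fermi liquid. In particular, the energy is differentiable in the polarization $\rho_\up-\rho_\dn$.

Kohn and Luttinger \cite{KL} predicted that this picture is incomplete, since repulsive fermions should ultimately form pairs and lose their Fermi surface. An expansion with an error term cannot decide such a question. It cannot even show that the magnetization vanishes exactly, a problem raised for the Hubbard model by Lieb \cite{Lieb93}. The tools that give exact information need special structure, such as one dimension \cite{LM} or spin reflection positivity \cite{Lieb89}. The repulsive gas in $\R^3$ has neither.

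Here we ask whether a Hamiltonian of the class considered in \cite{GHNS} can have a pairing gap at all, and we show that it can.

Let $\Lambda=(\R/L\Z)^3$ and
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}V(x_i-x_j),
\end{equation}
where $V$ is periodized. The sector with $N_\sigma$ particles of spin $\sigma$, $N=N_\up+N_\dn$, consists of the functions in $L^2(\Lambda^N)$ that are antisymmetric in the first $N_\up$ and in the last $N_\dn$ variables. Its lowest energy is $E_L(N_\up,N_\dn)$. As $L\to\infty$ and $N_\sigma/L^3\to\rho_\sigma$, the ratio $E_L/L^3$ converges to a convex function $e(\rho_\up,\rho_\dn)$ \cite{Ruelle}. For a normalized state, $\gamma_\sigma$ is the one-particle density matrix of spin $\sigma$. The momentum distribution is $n_\sigma(k)=L^{-3}\langle e^{ik\cdot x},\gamma_\sigma e^{ik\cdot x}\rangle$, $k\in(2\pi/L)\Z^3$.

\begin{theorem}[Pairing gap from repulsion]\label{thm}
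There are a radial function $0\le V\in C_c^\infty(\R^3)$, a nonempty open interval $I$ and constants $\Delta,c,C>0$ with the following properties. Let $\mu\in I$, $L\ge C$ and $E_0=\min_{N_\up,N_\dn}\big(E_L(N_\up,N_\dn)-\mu N\big)$.
\begin{itemize}
\item[(i)] For all $N_\up,N_\dn$,
\begin{equation}\label{eq:gap}
E_L(N_\up,N_\dn)-\mu N\ \ge\ E_0+\Delta\,|N_\up-N_\dn| .
\end{equation}
\item[(ii)] Every ground state in a sector attaining $E_0$ is a spin singlet with $c\le N/L^3\le C$. For measurable $A,B\subset\Lambda$ of diameter at most $1$, and for all $k,k'$, it satisfies
\begin{equation}\label{eq:decay}
\|\one_A\gamma_\sigma\one_B\|\le Ce^{-c\dist(A,B)},\qquad |n_\sigma(k)-n_\sigma(k')|\le C|k-k'| .
\end{equation}
\item[(iii)] For all $\rho=\rho_\up+\rho_\dn$ in a nonempty open interval,
\begin{equation}\label{eq:cusp}
e(\rho_\up,\rho_\dn)\ \ge\ e(\rho/2,\rho/2)+\Delta\,|\rho_\up-\rho_\dn| .
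\end{equation}
\end{itemize}
\end{theorem}

By \eqref{eq:gap}, every unpaired fermion costs at least $\Delta$, uniformly in the volume. By \eqref{eq:cusp}, a small Zeeman field produces no magnetization. The Lipschitz bound in \eqref{eq:decay} rules out a jump of the momentum distribution. We know of no earlier proof of a spin gap for a translation-invariant continuum gas with a nonnegative pair potential in more than one dimension.

The theorem falls short of the Kohn--Luttinger prediction in three ways. First, $V$ is built for the purpose. It is repulsive in the sense $V\ge0$ of \cite{LSS,GHNS}, but it is not monotone. Second, the particle spacing is comparable to the range of $V$, so the dilute regime remains open. Third, the pairs are tightly bound singlets, grouped three at a time into molecules. We expect these to form a solid, and we make no claim about off-diagonal long-range order.

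On lattices, pair binding from repulsion has been studied in small clusters \cite{CK}, and perturbations of gapped classical models are covered by quantum Pirogov--Sinai theory \cite{BKU,DFF}. That theory does not apply here, since a continuum gas has gapless density modes. The closest earlier work is Grover's proof of a Mott gap and a spin gap in the strongly coupled Hubbard model \cite{Grover}. We share with it the idea that a net charge forces a defect to extend through all of imaginary time. Our way of bounding such defects, Lemma~\ref{lem:slice}, is different. It is a matrix-valued version of Agmon's method \cite{Agmon}.

\section{Key ingredients in the proof}

\noindent\textbf{Notation.} The potential will depend on a large length $R$, and we take $L\ge100R$. Constants $c,C$ are independent of $R$, $L$, the particle numbers and the chemical potentials, except in the proof of Theorem~\ref{thm}, where $R$ is fixed. Inequalities between operators are meant as forms, on every sector.

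\subsection{Heuristic ideas}

At distances of order $1$ the potential has two narrow windows in which it is small. They allow up to six particles to stay together cheaply, and the best six-particle state consists of three singlet pairs. At distances of order $R$ these clusters repel each other like classical charges.

Forming a cluster gains no energy in empty space, but it does at positive density. The classical energy is affine in the charge of any one cluster, and letting a neighbour move makes it strictly concave. Hence a cluster of one to five particles can always be improved, by deleting it or by completing it to six. This is the relaxation mechanism of Anderson's negative-$U$ centres \cite{Anderson}. Clustering of classical repulsive particles is also well known \cite{Mladek}.

Every defect can therefore be repaired locally with a definite gain in energy. By itself this only shows that defects are rare. To obtain an exact gap we show that they cannot connect over long distances in space-time.

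\subsection{The potential and the defect functions}

Fix a smooth function $U$ on $[0,\infty)$ with $U=21$ on $[0,1]$, $U'<0$ on $(1,2)$, $U(3/2)\ge3$ and $U=0$ on $[2,\infty)$. Let $\eta\in(0,1]$ be the constant of Lemma~\ref{lem:classical}, which depends only on $U$. For a function $v\ge0$, let $\varepsilon(p,q)$ be the bottom of the spectrum of $-\sum_i\Delta_{x_i}+\sum_{i<j}v(|x_i-x_j|)$ for $p$ fermions of spin $\up$ and $q$ of spin $\dn$ in $\R^3$.

\begin{proposition}[A singlet molecule]\label{prop:molecule}
There are $\mu_0>0$ and a smooth function $v\ge0$ on $[0,\infty)$, constant near $0$ and equal to $21\mu_0$ on $[2,\infty)$, such that:
\begin{itemize}
\item[(a)] among any seven points of $\R^3$ there are two with $v(|x_i-x_j|)\ge21\mu_0$;
\item[(b)] $\varepsilon(3,3)\le\eta\mu_0/8$;
\item[(c)] $\varepsilon(p,q)>\varepsilon(3,3)$ if $p+q=6$ and $p\ne3$.
\end{itemize}
\end{proposition}

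Fix $0<\Delta_*\le\eta\mu_0/8$ with $\varepsilon(p,q)\ge\varepsilon(3,3)+\Delta_*$ in (c), and put $h_0=\Delta_*/100$. Our potential is
\begin{equation}\label{eq:V}
V(x)=\tfrac1{21}\,v(|x|)\,U(|x|/R).
\end{equation}
Thus $V(x)=v(|x|)$ for $|x|\le R$, and $V(x)=\mu_0U(|x|/R)$ for $|x|\ge2$. We allow two chemical potentials and set
\[
\cH=H_N-\mu_\up N_\up-\mu_\dn N_\dn,\qquad |\mu_\sigma-\mu_0|\le h_0 .
\]
From now on $E_0$ is the lowest energy of $\cH$ over all sectors. It is attained, by \eqref{eq:stable} below.

Divide $\Lambda$ into equal closed cubes of side between $R$ and $2R$, called \emph{cells}. For a cell $Q$ let $Q^t=\{x:\dist(x,Q)\le tR\}$. Given $X=(x_1,\dots,x_N)$, let $r^\sigma_k(i)$ be the distance from $x_i$ to the $k$-th nearest particle of spin $\sigma$. Particle $i$ itself is counted, and the value is $\infty$ if there are too few particles. Define
\begin{align}
d_i&=\min\Big\{2,\ \max_\sigma\max\big\{0,\ 100\,r_3^\sigma(i)/R-1,\ 2-2\,r_4^\sigma(i)/R\big\}\Big\},\\
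D_Q&=\max_i\,\big(1-\dist(x_i,Q)/R\big)_+\,d_i,\qquad f_Q=\min\{D_Q,1\}.
\end{align}
Particle $i$ is \emph{defective} if $d_i>1$. If it is not defective, then exactly three particles of each spin lie within $R/50$ of $x_i$, and all others are at distance at least $R/2$.

The functions $D_Q$ and $f_Q$ are Lipschitz and invariant under permutations of particles of equal spin. They are built by maxima and minima from functions of at most two particles. So for almost every $X$ at most two gradients $\nabla_if_Q$ are nonzero. These belong to particles in $Q^2$ and are bounded by $C/R$. Since the sets $Q^2$ have bounded overlap, every set $F$ of cells satisfies
\begin{equation}\label{eq:grad}
\sum_i\Big(\sum_{Q\in F}|\nabla_if_Q|\Big)^2\le C|F|/R^2 .
\end{equation}

\subsection{Main propositions and the proof of Theorem \ref{thm}}

\begin{proposition}[Local cost of defects]\label{prop:local}
There is $\kappa>0$, independent of $R$, such that for large $R$ and every set $F$ of cells
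\[
\cH-E_0\ \ge\ \kappa\sum_{Q\in F}f_Q-C|F|/R .
\]
\end{proposition}

It is essential that $E_0$ is the exact ground state energy, and that the error is proportional to $|F|$ and not to the volume. Joint estimates for arbitrary sets of cells are also used in the recent proof of Bose--Einstein condensation \cite{OAI}, where the path measure is positive.

\begin{proposition}[Peierls bounds]\label{prop:peierls}
For $R$ large, $E_0$ is attained only in sectors with $N_\up=N_\dn\in3\Z$. Every state with energy $E_0$ satisfies, for all cells $Q,Q'$,
\begin{equation}\label{eq:cells}
\|\one_Q\gamma_\sigma\one_{Q'}\|\le Ce^{-c\dist(Q,Q')/R}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
Fix $R$ large, $\Delta=h_0/2$ and $I=(\mu_0-\Delta,\mu_0+\Delta)$.

(i) Apply Proposition~\ref{prop:peierls} with $\mu_\up=\mu+h$, $\mu_\dn=\mu-h$ and $|h|\le\Delta$. The minimum is attained at $N_\up=N_\dn$, so it does not depend on $h$. The choices $h=\pm\Delta$ give \eqref{eq:gap}.

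(ii) A ground state of nonzero total spin would have a degenerate partner with the same $N$ and with $N_\up\ne N_\dn$, contrary to \eqref{eq:gap}. The bound $N\le CL^3$ follows from $E_0\le0$ and \eqref{eq:stable}. Placing copies of the state $\Theta_6$ of Section~\ref{sec:surgery} at spacing $3R$ gives $-\mu N\le E_0\le-cL^3$. The first bound in \eqref{eq:decay} follows from \eqref{eq:cells}. For $q\in(2\pi/L)\Z^3$ we have
\[
\|\one_Q[\gamma_\sigma,e^{iq\cdot x}]\one_{Q'}\|\le C|q|\,\big(R+\dist(Q,Q')\big)\,\|\one_Q\gamma_\sigma\one_{Q'}\| .
\]
Schur's test gives $\|[\gamma_\sigma,e^{iq\cdot x}]\|\le C|q|$, and hence $|n_\sigma(k+q)-n_\sigma(k)|\le C|q|$.

(iii) Let $\bar e(\rho)=e(\rho/2,\rho/2)$. Along a subsequence, the densities of the minimizing sectors converge to some $\rho_\mu>0$. Then \eqref{eq:gap} yields
\[
e(\rho_\up,\rho_\dn)-\mu\rho\ \ge\ \bar e(\rho_\mu)-\mu\rho_\mu+\Delta|\rho_\up-\rho_\dn| .
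\]
Thus $\mu$ is a subgradient of $\bar e$ at $\rho_\mu$, and \eqref{eq:cusp} holds wherever $\bar e$ has a subgradient in $I$.

It remains to see that such densities fill an interval. Dilate a ground state of density $\rho$ by a factor $t$ near $1$. The second $t$-derivative of its energy is bounded by a multiple of the kinetic energy plus the expected number of pairs within distance $3R$. By \eqref{eq:stable} this is $O(L^3)$. Therefore $\phi(t)=t^3\bar e(\rho/t^3)$ satisfies $\phi(1+\tau)+\phi(1-\tau)-2\phi(1)\le C_\rho\tau^2$. The convex function $\bar e$ thus has no kinks, so it is $C^1$. Hence $\{\rho>0:\bar e'(\rho)\in I\}$ is a nonempty open interval.
\end{proof}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:pre} contains a classical lemma and the proof of Proposition~\ref{prop:molecule}. Propositions~\ref{prop:local} and~\ref{prop:peierls} are proved in Sections~\ref{sec:local} and~\ref{sec:peierls}.

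\section{Preliminaries}\label{sec:pre}

\subsection{Classical relaxation}

\begin{lemma}\label{lem:classical}
There is $\eta\in(0,1]$ with the following property. Let $z_0,z_1,\ldots$ be finitely many points in $\R^3$ at mutual distances at least $5/4$, with weights $k_a\in\{1,\dots,6\}$, and let
\[
\mathcal E=\sum_{a<b}k_ak_bU(|z_a-z_b|)-\sum_ak_a .
\]
If $k_0\le5$, then $\mathcal E$ can be lowered by at least $\eta$ by changing $k_0$ to $0$ or $6$ and moving at most one other point. That point lies within distance $2$ of $z_0$ and moves by at most $1/8$.
\end{lemma}

\begin{proof}
Every ball of radius $3$ contains a bounded number of the points. Let $P=\sum_{b\neq0}k_bU(|z_0-z_b|)$. If $P\le1/2$, raising $k_0$ to $6$ lowers $\mathcal E$ by at least $1/2$.

Otherwise some point, say $z_1$, has $U(r)\ge c$, where $r=|z_1-z_0|$. Then $r$ lies in a fixed compact subset of $(1,2)$, so $U'(r)\le-c$. Let $m$ equal $6-k_0$ with probability $k_0/6$ and $-k_0$ otherwise. Then $\mathbb Em=0$, $\mathbb Em^2\ge5$ and $|m|\le5$. Replace $k_0$ by $k_0+m$ and $z_1$ by $z_1'=z_1+\tau m(z_1-z_0)/r$, where $0<\tau\le1/40$. With $G(z)=k_1\sum_{b\ne1}k_bU(|z-z_b|)$, the energy changes by
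\[
m(P-1)+\big[G(z_1')-G(z_1)\big]+mk_1\big[U(r+\tau m)-U(r)\big].
\]
By Taylor's formula the expectation is at most $(-c\tau+C\tau^2)\,\mathbb Em^2$. For a small fixed $\tau$, one of the two values of $m$ gives the claim.
\end{proof}

\subsection{Geometry of the molecule}

Let $s>0$ be small and $w=s^{3/2}$. Call a finite configuration in $\R^3$ \emph{admissible} if all its pair distances lie in the two windows $[s,s+w]$ and $[1,1+w]$. It then splits into \emph{groups}, with short distances inside each group and long distances between groups.

\begin{lemma}\label{lem:geometry}
For small $s$, an admissible configuration has at most six points. If it has six, it consists of three groups of two or of two groups of three.
\end{lemma}

\begin{proof}
We claim that if there are $m$ groups, then each has at most $5-m$ points. The lemma follows, since $m(5-m)\le6$ with equality only for $m=2,3$.

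Suppose the claim fails along a sequence $s\to0$. After deleting points, translating and passing to a subsequence, we have a group $0,x_1,\dots,x_{g-1}$ and points $z_1,\dots,z_{m-1}$ from distinct other groups, with $m+g=6$ fixed. We may assume that all $z_a$ and $x_b/s$ converge. In each of the two families the limits are unit vectors at mutual distance $1$, so they are linearly independent. Moreover $2x_b\cdot z_a-|x_b|^2=|z_a|^2-|z_a-x_b|^2=O(w)$ and $w/s\to0$. The two limiting families are therefore orthogonal to each other. This gives $m+g-2=4$ independent vectors in $\R^3$, which is impossible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:molecule}}

Consider the right prism of height $s+w/2$ over an equilateral triangle of side $1+w/2$. Since $s^2/w\to0$, for small $s$ all its distances lie in the interior of the middle halves of the two windows. Fix $s$ so that this and Lemma~\ref{lem:geometry} hold, and $s+w<1/100$.

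Choose smooth functions $b_1,b_2,b_3:[0,\infty)\to[0,1]$ as follows:
\begin{itemize}
\item $b_1=1$ on $[0,1/100]$ and $b_1=0$ on $[1/10,\infty)$;
\item $b_2=1$ outside the two windows and $b_2=0$ on their middle halves;
\item $b_3>0$ exactly on $(1/100,1/10)$.
\end{itemize}
We remove the centre of mass and work on $\{X\in\R^{18}:\sum_ix_i=0\}$. Take a smooth normalized function supported so near the prism that all distances stay in the middle halves of the windows. Let $\beta>0$ be its kinetic energy, and set
\[
\mu_0=32\beta/\eta,\qquad v=\beta b_1+21\mu_0b_2+Kb_3 ,
\]
with $K$ to be chosen. Property (a) follows from Lemma~\ref{lem:geometry}.

\medskip\noindent\textbf{The limit $K=\infty$.} Let $W_0$ be the six-particle potential energy for $K=0$. Let $\cD$ be the open set on which no pair distance lies in $[1/100,1/10]$. Define $e_0$ as the infimum of
\[
\mathcal Q(\psi)=\int|\nabla\psi|^2+W_0|\psi|^2
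\]
over normalized $\psi\in H^1$ that vanish almost everywhere outside $\cD$. No symmetry is imposed. The prism gives $e_0\le4\beta$.

Outside a compact set we have $W_0\ge21\mu_0>e_0$. By Rellich's theorem and lower semicontinuity this implies:
\begin{itemize}
\item[$(*)$] Every normalized sequence with $\limsup\mathcal Q(\psi_n)\le e_0$ has a subsequence converging weakly in $H^1$ and in $L^2_{\rm loc}$ to some $\psi\ne0$ with $\mathcal Q(\psi)\le e_0\|\psi\|^2$.
\end{itemize}
In particular $e_0$ is attained. The functions that vanish outside $\cD$ and satisfy $\mathcal Q(\psi)=e_0\|\psi\|^2$ form a linear space, and we call them minimizers.

On $\cD$, being closer than $1/100$ is an equivalence relation. Hence $\cD$ is the union of sets $\cD_\pi$, indexed by the partitions $\pi$ of the six labels and lying at positive distance from each other. The minimization problem splits accordingly. If $\pi$ is not a pairing, then by Lemma~\ref{lem:geometry} a point of $\cD_\pi$ is either inadmissible or has six short distances. In both cases $W_0\ge6\beta>e_0$. So minimizers vanish on $\cD_\pi$ unless $\pi$ is a pairing.

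Let $\pi$ be a pairing and let $\tau$ exchange the two members of one pair. Then $\tau$ maps every connected component of $\cD_\pi$ to itself. Indeed, starting from $X\in\cD_\pi$, multiply the three midpoints by $t\ge1$ and keep the relative vectors fixed. A distance between different pairs has the form $|td+h|$ with $|h|<1/100<|d|$, so it increases with $t$. For large $t$ rotate the chosen pair until its members have changed places, and then undo the dilation. This joins $X$ to $\tau X$ inside $\cD_\pi$.

If $\psi$ is a real minimizer, so is $|\psi|$, and both solve $(-\Delta+W_0-e_0)\psi=0$ in $\cD$. By Harnack's inequality, on each component $\psi$ either vanishes or has a strict sign. Therefore \emph{a minimizer that is odd under $\tau$ vanishes on $\cD_\pi$}.

\medskip\noindent\textbf{Proof of (b).} Take a nonzero minimizer $\psi\ge0$ supported on $\cD_\pi$, where $\pi=\{14\}\{25\}\{36\}$. Antisymmetrize it in the labels $1,2,3$ and in the labels $4,5,6$. Only terms that apply the same permutation to both triples contribute on $\cD_\pi$, and these have sign $+1$. The result is a nonzero minimizer on which the $b_3$ term vanishes. So $\varepsilon(3,3)\le e_0\le\eta\mu_0/8$ for every $K$.

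\medskip\noindent\textbf{Proof of (c).} Suppose that $p\ne3$ and $\varepsilon(p,6-p)\le e_0$ along a sequence $K\to\infty$. Applying $(*)$ to approximate ground states gives a nonzero $\psi$ in that sector. By Fatou's lemma it vanishes outside $\cD$, so it is a minimizer. Every pairing contains two labels of equal spin, and $\psi$ is odd under their exchange. Thus $\psi=0$, a contradiction. For large $K$ we conclude that $\varepsilon(p,6-p)>e_0\ge\varepsilon(3,3)$. \qed

\section{The local cost of defects}\label{sec:local}

\subsection{Removing and inserting particles}\label{sec:surgery}

Consider $k$ points in a set of diameter at most $R$. Averaging Proposition~\ref{prop:molecule}(a) over the seven-point subsets gives $\sum_{i<j}V\ge\mu_0k(k-1)/2$ for $k\ge7$. Consequently
\begin{equation}\label{eq:stable}
\sum_{i<j}V(x_i-x_j)\ge\mu_0\Big(\frac{k(k-1)}2-15\Big)\ \text{ for all }k,\qquad
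\sum_{i<j}V(x_i-x_j)\ge3\mu_0k\ \text{ for }k\ge7 .
\end{equation}

Fix a smooth, compactly supported, normalized state $\Theta_6$ of three particles of each spin, with energy at most $\varepsilon(3,3)+\Delta_*/4$ for the potential $v$. Since $v\ge0$, freezing $6-k$ of its coordinates at suitable values and normalizing gives $k$-particle states $\Theta_k$, $1\le k\le5$, with the same bound. Put $\ell=\sqrt R$. For large $R$, all particles of these states lie within $\ell$ of the origin.

\begin{lemma}\label{lem:surgery}
Let $(\phi_\omega)$ be finitely many real Lipschitz functions on $\Lambda^N$ with $\sum_\omega\phi_\omega^2=1$. For each $\omega$ let $S_\omega$ be a set of labels and $\Theta_\omega$ a smooth normalized state, possibly the vacuum, with density $\varrho_\omega$. Assume that $\phi_\omega$ is invariant under spin-preserving permutations of the labels outside $S_\omega$, and that these particles avoid the support of $\varrho_\omega$ where $\phi_\omega\ne0$. Then
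\[
\cH-E_0\ \ge\ \sum_\omega\phi_\omega(A_\omega-B_\omega)\phi_\omega-\sum_\omega|\nabla\phi_\omega|^2 .
\]
Here $A_\omega$ is the sum of all terms of $\cH$ that involve a label in $S_\omega$, and
$B_\omega=\langle\Theta_\omega,\cH\Theta_\omega\rangle+\sum_{i\notin S_\omega}(V*\varrho_\omega)(x_i)$.
\end{lemma}

\begin{proof}
By the IMS formula it suffices to show $\langle\phi_\omega\Psi,(\cH-A_\omega+B_\omega-E_0)\phi_\omega\Psi\rangle\ge0$. Freeze the coordinates in $S_\omega$. In the remaining ones, $\phi_\omega\Psi$ is a fermionic wave function. Form its antisymmetrized product with $\Theta_\omega$. The two factors have disjoint spatial supports, so there are no exchange terms, and the energy of the product is the expectation of $\cH-A_\omega+B_\omega$. This is at least $E_0$. Now integrate over the frozen coordinates.
\end{proof}

\begin{lemma}\label{lem:number}
Let $\mathcal N_F$ be the number of particles in $\bigcup_{Q\in F}Q^9$. Then $\mathcal N_F\le\cH-E_0+C|F|$.
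\end{lemma}

\begin{proof}
Let $\vartheta(x)=\exp(-\dist(x,\bigcup F)/R)$ and $p=\sin^2\vartheta$. Use Lemma~\ref{lem:surgery} without insertions, with the functions $\phi_S=\prod_{i\in S}\sin\vartheta(x_i)\prod_{i\notin S}\cos\vartheta(x_i)$. The localization error is $\sum_i|\nabla\vartheta(x_i)|^2\le2R^{-2}\sum_ip(x_i)$. Dropping the kinetic energy in $A_S$, we obtain
\[
\cH-E_0\ge\sum_{i<j}\max\{p(x_i),p(x_j)\}\,V(x_i-x_j)-C\sum_ip(x_i).
\]
Also $\mathcal N_F\le C\sum_ip(x_i)$. Split each cell into $64$ equal cubes $\Box$, with occupation numbers $k_\Box$. On each of them, $p$ is comparable to its minimum $p_\Box$. By \eqref{eq:stable},
\[
\cH-E_0-\mathcal N_F\ge\sum_\Box p_\Box\,(ck_\Box^2-Ck_\Box-C)\ge-C\sum_\Box p_\Box\ge-C|F|. \qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

The cells can be split into a bounded number of classes, each consisting of cells at mutual distance at least $20R$. By averaging over the classes and decreasing $\kappa$, we may assume that $F$ lies in one class.

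\medskip\noindent\textbf{Measuring positions.} Choose a finite smooth partition $\chi_0^2+\sum_{j\ge1}\chi_j^2=1$ of $\Lambda$ with the following properties. The function $\chi_0$ vanishes on $Q^8$ for all $Q\in F$. Each other $\chi_j$ is supported in one of the sets $Q^9$, $Q\in F$, and within distance $\ell$ of a point $y_j$. Finally, $\sum_{j\ge0}|\nabla\chi_j|^2\le C\ell^{-2}$.

A \emph{report} is a vector $(j_1,\dots,j_N)$, and it has amplitude $\prod_i\chi_{j_i}(x_i)$. If $j_i\ge1$, we say that particle $i$ reports the point $y_{j_i}$. For each $Q\in F$ we look at the points reported for that cell and apply the first of the following moves that is available. Choices are made in a fixed order, using only the numbers of particles of each spin that report each point. The \emph{gain} of a move is its contribution to $A-B$ in Lemma~\ref{lem:surgery}. The estimates hold wherever the amplitude of the report is nonzero.

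\medskip\noindent\emph{Move 1. Two reported points have distance in $[10\ell,7R/5]$.} Remove all particles that report the first point. Each of them has interaction at least $3\mu_0$ with a particle that reports the second. The gain is at least $\mu_0$.

\medskip
If Move 1 is not available, then being closer than $10\ell$ is an equivalence relation on the reported points. It divides the reporting particles into \emph{clusters}. Choose one reported point in each cluster as its anchor. Particles lie within $11\ell$ of their anchor, and distinct anchors are more than $7R/5$ apart.

\medskip\noindent\emph{Move 2. Some cluster has at least seven particles.} Remove it. By \eqref{eq:stable} the gain is at least $\mu_0$.

\medskip\noindent\emph{Move 3. Some cluster anchored in $Q^2$ has at most five particles.} Apply Lemma~\ref{lem:classical} to the anchors, scaled by $1/R$, with the cluster sizes as weights. Remove the cluster and, if its new weight is $6$, insert $\Theta_6$ at its anchor. If a second anchor of weight $k$ moves, remove its cluster and insert $\Theta_k$ at the new position.

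All removed and inserted particles lie in $Q^5$. They interact only with boundedly many particles, and these all report points for $Q$. Replacing positions by anchors in the interactions between different clusters therefore causes an error $O(\ell/R)$. The internal energy of the removed clusters is nonnegative, and at most $24$ particles are removed or inserted. The gain is at least
\[
\eta\mu_0-2\big(\varepsilon(3,3)+\Delta_*/4\big)-24h_0-C\ell/R\ \ge\ \eta\mu_0/2 .
\]

\noindent\emph{Move 4. Some cluster anchored in $Q^2$ has six particles, with spin numbers $(p,q)\ne(3,3)$.} Replace it by $\Theta_6$ at the same anchor. As checked below, its kinetic and internal potential energy together are at least $\varepsilon(p,q)$. The gain is at least
\[
\Delta_*-\Delta_*/4-12h_0-C\ell/R\ \ge\ \Delta_*/2 .
\]

Suppose that no move is available. Then every particle in $Q^1$ belongs to a cluster with three particles of each spin and diameter at most $22\ell\le R/100$, and all other particles are at distance at least $R$ from it. Hence $f_Q=0$.

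\medskip\noindent\textbf{Conclusion.} The \emph{outcome} $\omega$ of a report records which moves are made, the label set of each removed collection with its point or anchor, and the inserted states with their positions. It does not record the reports of the other particles. Let $\phi_\omega\ge0$ be the square root of the sum of the squared amplitudes of all reports with outcome $\omega$. Then $\sum_\omega\phi_\omega^2=1$, and by the Cauchy--Schwarz inequality
\[
\sum_\omega|\nabla\phi_\omega|^2\le\sum_i\sum_{j\ge0}|\nabla\chi_j(x_i)|^2\le C\,\mathcal N_F/R .
\]

The function $\phi_\omega$ is invariant under spin-preserving permutations of the remaining particles, and of the particles within each removed cluster. The first invariance allows us to use Lemma~\ref{lem:surgery}, with $\Theta_\omega$ the antisymmetrized product of the inserted states. The second shows that $\phi_\omega\Psi$ is fermionic in the six particles of Move 4. These lie in a ball of radius $11\ell$, where $V=v$, which justifies the lower bound $\varepsilon(p,q)$.

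Gains in different cells add up, since interactions between particles removed for different cells are nonnegative, and states inserted for different cells do not interact. Every move gains at least $\Delta_*/2$, and a move is made for $Q$ whenever $f_Q>0$. Thus
\[
\cH-E_0\ge\frac{\Delta_*}2\sum_{Q\in F}f_Q-C\,\mathcal N_F/R .
\]
Inserting Lemma~\ref{lem:number} completes the proof for large $R$. \qed

\section{The Peierls argument}\label{sec:peierls}

Write $\cH-E_0=-\Delta+W$ on $\Lambda^N$, and let $X_t$ be Brownian motion with generator $\Delta$. The Feynman--Kac formula reads
\[
(e^{-t(\cH-E_0)}\psi)(X)=\mathbb E_X\Big[e^{-\int_0^tW(X_{t'})\,dt'}\psi(X_t)\Big].
\]
We cannot estimate this by absolute values, since that would replace $E_0$ by the bosonic energy. Instead we restrict the paths to permutation-invariant events and bound the resulting operators on the fermionic sectors.

Fix constants, all independent of $R$, by
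\[
\Gamma=80^2,\qquad \theta=\frac1{2\Gamma}=4e^{-\lambda},\qquad \delta=\lambda/\kappa .
\]
A \emph{block} is a set $Q\times[m\delta,(m+1)\delta]$ with $m\in\Z$. Each block touches at most $80$ others. So at most $\Gamma^n$ connected sets of $n$ blocks contain a given block. For a given path, a block is \emph{bad} if $D_Q(X_t)>1$ at some time in its interval, and \emph{good} otherwise.

\subsection{One time step}

For disjoint sets $B,G$ of cells, let $T_{B,G}$ be given by the Feynman--Kac formula on $[0,\delta]$, restricted to the paths for which the blocks over $B$ are bad and those over $G$ are good.

\begin{lemma}\label{lem:slice}
For large $R$ we have $\|T_{B,G}\|\le\theta^{|B|}$ on every fermionic sector.
\end{lemma}

\begin{proof}
For $z>0$ let $Y_Q=z\one_{\{D_Q>1\}}$. Paths are continuous and $\{D_Q>1\}$ is open. So, as $z\to\infty$, $\exp(-\int_0^\delta Y_Q(X_t)\,dt)$ tends to the indicator that the block is good. By dominated convergence,
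\begin{equation}\label{eq:alternating}
T_{B,G}\psi=\lim_{z\to\infty}\sum_{S\subset B}(-1)^{|S|}u_S(\delta),\qquad
u_S(t)=\exp\Big(-t\Big(\cH-E_0+\sum_{Q\in G\cup S}Y_Q\Big)\Big)\psi .
\end{equation}

Regard $u=(u_S)$ as a fermionic wave function with values in $\bigotimes_{Q\in B}\mathbb C^2$. On the factor $Q$ let $\nu_Q=\mathrm{diag}(0,1)$, and let $\Pi_Q$ be the orthogonal projection onto $(1,-1)$. Then
\[
\partial_tu=-(\cH-E_0+Y)u,\qquad Y=\sum_{Q\in G}Y_Q+\sum_{Q\in B}Y_Q\nu_Q\ge0,\qquad u(0)=\psi\otimes(1,1)^{\otimes B}.
\]
We use the matrix-valued weight
\begin{equation}
\Phi(t,X)=\lambda\sum_{Q\in B}\Big[\frac t\delta\,f_Q(X)+\big(1-f_Q(X)\big)\Pi_Q\Big].
\end{equation}
It commutes with $Y$. Indeed, where $Y_Q\ne0$ we have $f_Q=1$, so $\Phi$ acts trivially on the factor $Q$.

In the joint eigenbasis of the $\Pi_Q$, the weight is diagonal. Its entries are permutation-invariant Lipschitz functions, with squared gradient at most $C\lambda^2|B|/R^2$ by \eqref{eq:grad}. Agmon's identity, applied to each component of $\xi=e^\Phi u$, gives for $0<t\le\delta$
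\[
\frac12\frac d{dt}\|\xi\|^2=\Big\langle\xi,\Big[\kappa\sum_{Q\in B}f_Q+|\nabla\Phi|^2-(\cH-E_0)-Y\Big]\xi\Big\rangle
\le C\Big(\frac1R+\frac{\lambda^2}{R^2}\Big)|B|\,\|\xi\|^2 .
\]
Here we used Proposition~\ref{prop:local}, which applies because every component of $\xi$ is fermionic. For large $R$ it follows that $\|\xi(\delta)\|\le2^{|B|}\|\xi(0)\|$.

Each $\Pi_Q$ annihilates $u(0)$. Thus $\xi(0)=u(0)$, which has norm $2^{|B|/2}\|\psi\|$. At $t=\delta$, the vector $(1,-1)^{\otimes B}$ is an eigenvector of $\Phi$ with eigenvalue $\lambda|B|$, for every $X$. The sum in \eqref{eq:alternating} is the scalar product of $u(\delta)$ with this vector. Its norm is therefore at most
\[
2^{|B|/2}e^{-\lambda|B|}\|\xi(\delta)\|\le(4e^{-\lambda})^{|B|}\|\psi\|. \qedhere
\]
\end{proof}

By the Markov property the estimate extends to several time steps. Prescribing $n$ blocks to be bad, and any others to be good, gives an operator of norm at most $\theta^n$.

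\subsection{Conservation of charge}

The \emph{charge} of a set of particles is its pair of spin numbers, taken in the group $\Z^2/\Z(3,3)$. Join two particles if their distance is less than $R/4$, and call the connected sets of this graph \emph{components}. A component with a nondefective particle consists of three particles of each spin and has diameter at most $R/25$. We call it a \emph{molecule}. Its charge is zero. Every other component consists of defective particles only.

Fix a path, and mark a set of blocks that includes all bad ones. The connected components of the union of the marked blocks are called \emph{islands}. They are disjoint compact sets. A defective particle lies in a bad block, and points at distance less than $R$ lie in cells that touch. So at each time, a component that is not a molecule lies in a single island. For an island $\cK$, let $q_\cK(t)$ be the total charge of the components contained in $\cK$ at time $t$.

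\begin{lemma}\label{lem:charge}
The charge $q_\cK(t)$ is constant along the path.
\end{lemma}

\begin{proof}
Fix $t_0$, and group the particles at that time using the larger threshold $R/3$. For $t$ near $t_0$, each group is a union of components. A group with a nondefective particle at time $t_0$ stays a single component of charge zero. In any other group all particles stay defective. The group then lies in one island, which by continuity is the same for all $t$ near $t_0$. It contributes its total charge to that island and nothing to the others. So $q_\cK$ is locally constant.
\end{proof}

\subsection{Proof of Proposition \ref{prop:peierls}}

\noindent\textbf{The gap.} Consider a sector of nonzero total charge and paths on $[0,n\delta]$. Mark exactly the bad blocks. The charges of the islands add up to the total charge, so some island has nonzero charge. By Lemma~\ref{lem:charge} it extends from time $0$ to time $n\delta$. Call such an island \emph{crossing}. It has at least $n$ blocks.

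Since every path has a crossing island, inclusion--exclusion gives
\[
1=\sum_{m\ge1}(-1)^{m+1}\sum_{\{\cK_1,\dots,\cK_m\}}\one\{\cK_1,\dots,\cK_m\text{ are crossing islands}\},
\]
where the inner sum runs over families of distinct connected sets of blocks. Each event is either empty, or says that the blocks of the disjoint sets $\cK_a$ are bad and all other blocks touching them are good. Insert this identity into the Feynman--Kac formula. If $M$ is the number of cells, Lemma~\ref{lem:slice} shows that on this sector
\[
\|e^{-n\delta(\cH-E_0)}\|\le\exp\Big(M\sum_{j\ge n}(\Gamma\theta)^j\Big)-1=\exp(M2^{1-n})-1 .
\]
Letting $n\to\infty$ at fixed $L$ gives $\cH\ge E_0+\delta^{-1}\log2$ on the sector.

\medskip\noindent\textbf{Exponential decay.} Let $\cH\Omega=E_0\Omega$ and $\|\Omega\|=1$. Let $g,g'$ be normalized functions supported in $Q,Q'$, and let $a_\sigma(\cdot)$ be the annihilation operators. We have to bound
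\begin{equation}\label{eq:twopoint}
\langle a_\sigma(g)\Omega,a_\sigma(g')\Omega\rangle=\big\langle a_\sigma(g)e^{-n\delta(\cH-E_0)}\Omega,\ a_\sigma(g')e^{-n\delta(\cH-E_0)}\Omega\big\rangle .
\end{equation}
The right side is an integral over two paths. They start from configurations $Z\cup\{x\}$ and $Z\cup\{y\}$, with a common $Z$ and with $x\in Q$, $y\in Q'$. Draw the first on $[0,n\delta]$ and the second, reversed, on $[-n\delta,0]$. Mark all bad blocks and the $54$ blocks that touch $Q\times\{0\}$. Let $\cK$ be the island containing the latter.

We claim that $\cK$ reaches one of the times $\pm n\delta$, or comes within $R/4$ of $Q'$ at time $0$. Suppose not. By Lemma~\ref{lem:charge}, applied to each path, $q_\cK$ vanishes for both configurations at time $0$.

Let $\mathcal C$ be the component of $x$ in $Z\cup\{x\}$. It lies in $\cK$: if it is a molecule, because it has small diameter, and otherwise because it lies in a single island. Hence no particle of $\mathcal C$ is joined to $y$. In the configuration $Z\cup\{y\}$, the set $\mathcal C\setminus\{x\}$ is therefore a union of components, all inside $\cK$. Adding $y$ changes only components that have a particle within $R/4$ of $y$, and these are not contained in $\cK$, before or after. All other components are the same in the two configurations. The two values of $q_\cK$ thus differ by the charge of one particle. This charge is nonzero, which proves the claim.

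For large $n$ the claim gives $|\cK|\ge n_0:=c\dist(Q,Q')/R$, where $|\cK|$ is the number of blocks. Split \eqref{eq:twopoint} according to the value of $\cK$. Each value prescribes $|\cK|-54$ blocks to be bad and certain others to be good. This condition is a product of one event for each path. Since $\|a_\sigma(g)\|,\|a_\sigma(g')\|\le1$, Lemma~\ref{lem:slice} bounds the absolute value of \eqref{eq:twopoint} by
\[
\sum_{j\ge n_0}\Gamma^j\theta^{\,j-54}\le C\,2^{-n_0}.
\]
This is \eqref{eq:cells}. \qed

\end{document}
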